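\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Oc}{\mathbb{O}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\SU}{\mathsf{SU}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\Or}{\mathsf{O}}
\newcommand{\Spin}{\mathsf{Spin}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ZI}{Z_{\mathrm{I}}}
\newcommand{\ZII}{Z_{\mathrm{II}}}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\title{A Counterexample to the Hopf Conjecture with Circle Symmetry}
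\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct $\SU(2)$-invariant metrics of positive sectional curvature on $\Sph^6\times\Sph^6$ and $\Sph^7\times\Sph^7$. Thus Hopf's conjecture on the Euler characteristic fails under circle symmetry, and even under nonabelian symmetry. We also show that it holds with circle symmetry up to dimension $10$ and with $T^2$-symmetry up to dimension $22$.
\end{abstract}
\maketitle

\section{Introduction}

Hopf conjectured that a closed even-dimensional manifold of positive sectional curvature has positive Euler characteristic. This has been a main test case for the \textit{Grove Symmetry Program}. With a large symmetry group much more is true: Grove and Searle classified the positively curved manifolds that have maximal symmetry rank or are fixed point homogeneous \cite{GS94,GS97}, and Nienhaus and Wulle did the same for orbifolds \cite{NWa}. For the Euler characteristic alone, the required rank of an isometric torus action was lowered from linear in the dimension \cite{PS} to logarithmic \cite{Ken}, then to five \cite{KWW}, to four \cite{Nie}, and recently to three \cite{NWb}.

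Without symmetry the conjecture is false. Following the construction of positive curvature on $\Sph^2\times\Sph^2$ by Brendle and Hung \cite{BH}, Guo, Fang and Lu found such a metric on $\Sph^3\times\Sph^3$ \cite{GFL}, and one on $\Sph^7\times\Sph^7$ is given in \cite{P1}. On the first two spaces a single Killing field already rules out positive curvature \cite{HK,PS}. This leaves the question whether a Killing field always forces positive Euler characteristic. Our main result is

\begin{maintheorem}\label{main:A}
For $n=6$ and $n=7$ there is a metric of positive sectional curvature on $\Sph^n\times\Sph^n$ that is invariant under an effective action of $\SU(2)$.
\end{maintheorem}

Here $\Sph^7$ and $\Sph^6$ are the unit spheres in the octonions $\Oc$ and in $\im\Oc$. The group $\SU(2)$ consists of the automorphisms of $\Oc$ that fix $\HH$ pointwise, and it acts diagonally. Its fixed point set is $\Sph^3\times\Sph^3$, respectively $\Sph^2\times\Sph^2$, and it acts freely elsewhere. We obtain

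\begin{maincor}\label{main:B}
There is a closed simply connected $14$-manifold with positive sectional curvature and Euler characteristic zero on which a circle acts effectively by isometries.
\end{maincor}

In particular, the rank three in \cite{NWb} cannot be lowered to one. The case $n=6$ shows that the Hsiang--Kleiner obstruction for $\Sph^2\times\Sph^2$ does not extend to all products $\Sph^{2m}\times\Sph^{2m}$.

\begin{rem}
Fixed point sets are totally geodesic, so Theorem \ref{main:A} also recovers the existence theorems of \cite{BH} and \cite{GFL}. We claim no novelty for the existence of positive curvature on $\Sph^n\times\Sph^n$ when $n=2,3,7$. The contribution of Theorem \ref{main:A} is the symmetry, together with the case $n=6$. We have not examined whether the metrics of \cite{P1} admit Killing fields. Our proof uses none of these existence theorems and needs no computer calculation.
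\end{rem}

In the other direction, there are no such examples in much smaller dimension:

\begin{maintheorem}\label{main:C}
Let $M$ be a closed positively curved manifold of even dimension with an effective isometric $T^r$-action. If $r=1$ and $\dim M\le10$, or if $r=2$ and $\dim M\le22$, then $\chi(M)>0$.
\end{maintheorem}

So the least dimension of a counterexample with circle symmetry is $12$ or $14$. We do not decide which. Nor do we settle the conjecture for $T^2$-actions in dimension $24$ and above. Rank two is now the only rank for which it is open.

The proof of Theorem \ref{main:A} begins with a Cheeger deformation \cite{Che} of the product metric along the diagonal $\SO(n+1)$. Its flat planes are tangent to two families of tori: products of a great circle with itself (type I) and products of two orthogonal great circles (type II). A second deformation, along $\mathsf G_2$ or $\Spin(7)$, leaves only those tori of type II that span a calibrated $4$-plane. The calibration gives an invariant perturbation that removes these. Two height functions then produce positive curvature, to second order, on all tori of type I but one. Finally, a Cheeger deformation along a circle makes the flats drift through the family, which lets us move some of this positivity to the last torus. The choices in the last two steps only involve $\im\HH$, and this is why $\SU(2)$ survives.

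The method of minimizing the curvature transversally to the set of flat planes is due to Brendle and Hung \cite{BH}. On $\Sph^3\times\Sph^3$, the two families of tori, the use of an invariant tensor for the second and the use of two height functions for the first appear in \cite{GFL}. Both papers finish with a third order calculation. For $\Sph^2\times\Sph^2$, a second order proof is given in \cite{P2}, and a shear related to our drift is used in \cite{P3}. Theorem \ref{main:C} adapts the localization argument of \cite{NWb}.

\subsection*{Structure}
Section \ref{sec:prelim} contains the tools. The nonnegatively curved starting metrics are described in Section \ref{sec:start}. We remove the tori of type II in Section \ref{sec:II} and those of type I in Section \ref{sec:I}, which proves Theorem \ref{main:A}. Section \ref{sec:low} proves Theorem \ref{main:C} and is independent of the others.

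\section{Preliminaries}\label{sec:prelim}

Let $(M,g)$ be a closed Riemannian manifold. We regard $\sec_g$ as a function on the Grassmann bundle $\Gr_2(TM)$, and we write $R_g(\xi,\eta)=g(R(\xi,\eta)\eta,\xi)$. Symmetric tensors are written as quadratic forms, so $(\alpha\beta)(\xi,\xi)=\alpha(\xi)\beta(\xi)$ for one-forms $\alpha,\beta$.

\begin{dfn}\mbox{}
\begin{enumerate}
\item A \emph{flat} is an immersion $f\colon\R^2\to M$ that maps lines to geodesics and for which $f^*g$ is constant.
\item A compact submanifold $Z\subset\Gr_2(TM)$ is a \emph{nondegenerate zero set} if $\sec_g=0$ on $Z$ and $\sec_g\ge c\dist(\cdot,Z)^2$ near $Z$ for some $c>0$.
\item If moreover $\sec_g>0$ outside $Z$, we call $g$ \emph{positive modulo $Z$}.
\end{enumerate}
\end{dfn}

\subsection{Cheeger deformations}
Let a compact group $\Gamma$ with a biinvariant metric act isometrically on $M$, and let $A^*$ be the action field of an element $A$ of its Lie algebra. For $t>0$ define $\mu$ and $P$ on $TM$ by
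\[
\la\mu(\xi),A\ra=g(\xi,A^*),\qquad P\xi=\xi+t\,\mu(\xi)^*.
\]
The Cheeger deformation $g^t$ is given by $g^t(P\xi,\eta)=g(\xi,\eta)$. It is $\Gamma$-invariant, and $g^t(P\xi,A^*)=\la\mu(\xi),A\ra$.

\begin{lem}\label{lem:cheeger}\mbox{}
\begin{enumerate}
\item $R_{g^t}(P\xi,P\eta)\ge R_g(\xi,\eta)+\frac{t^3}{4}\,|[\mu(\xi),\mu(\eta)]|^2$.
\item Let $\eta(r)$ be a vector field along the $g$-geodesic with initial vector $\xi$. The field $\exp(rt\mu(\xi))_*P\eta(r)$ lies along a curve with initial vector $P\xi$, and its $g^t$-covariant derivative at $r=0$ is
\[
\nabla^g_\xi\eta+\Big(t\,\tfrac{d}{dr}\mu(\eta)+\tfrac{t^2}{2}[\mu(\xi),\mu(\eta)]\Big)^*.
\]
\item If $f$ is a flat of $g$, then the elements $A_i=\mu(\partial_if)$ are constant. Suppose they commute, and put $\gamma(\theta)=\exp(t\theta_1A_1+t\theta_2A_2)$. Then $\theta\mapsto\gamma(\theta)f(\theta)$ is a flat of $g^t$, with coordinate fields $P\gamma_*\partial_if$.
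\end{enumerate}
\end{lem}

\begin{proof}
Scale the metric of $\Gamma$ by $1/t$. The action $\Gamma\times M\to(M,g^t)$ is a Riemannian submersion. In the left trivialization, the horizontal lift of $\gamma_*P\xi$ is $(t\mu(\xi),\xi)$. Thus (1) is O'Neill's inequality. Part (2) follows by projecting the covariant derivative of the lift, using $\nabla_AB=\frac12[A,B]$ for left invariant fields.

For (3), the form $f^*g(A^*,\cdot)$ is dual to a bounded Killing field on a Euclidean plane, so it is constant. If $[A_1,A_2]=0$, then $(\gamma,f)$ is a horizontal flat in $\Gamma\times M$, and it projects to a flat.
\end{proof}

\subsection{Second order perturbations}
For a smooth family of metrics $g_\epsilon=g+\epsilon h+\epsilon^2h_2+O(\epsilon^3)$ write
\[
\sec_{g_\epsilon}=u_0+\epsilon u_1+\epsilon^2u_2+O(\epsilon^3).
\]
The function $Lh:=u_1$ is linear in $h$. Let $Z$ be a nondegenerate zero set on which $Lh=0$. For $\sigma\in Z$ put
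\begin{equation}\label{eq:Q}
Q(\sigma)=\min_{z\in T_\sigma\Gr_2(TM)}\Big(\tfrac12\operatorname{Hess}u_0(z,z)+du_1(z)+u_2(\sigma)\Big).
\end{equation}
The expression depends only on $z$ modulo $T_\sigma Z$, and the Hessian is positive definite on this quotient. So $Q$ is continuous. It also varies continuously, uniformly in $\sigma$, when $(g,h,h_2,Z)$ varies smoothly subject to these hypotheses. The next lemma is the second order part of \cite[Section 2]{BH}.

\begin{lem}\label{lem:Q}\mbox{}
\begin{enumerate}
\item If $Q>0$ on $Z$, then $\sec_{g_\epsilon}>0$ on a fixed neighborhood of $Z$ for all small $\epsilon\ne0$.
\item Adding $\epsilon^2h'$ to $g_\epsilon$ adds $Lh'$ to $Q$.
\item Pulling $g_\epsilon$ back by a smooth family of diffeomorphisms that starts at the identity does not change $Q$.
\end{enumerate}
\end{lem}

\begin{proof}
In tubular coordinates $(\sigma,z)$ around $Z$,
\[
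\sec_{g_\epsilon}=\tfrac12\operatorname{Hess}u_0(z,z)+\epsilon\,du_1(z)+\epsilon^2u_2(\sigma)+O\big((|z|+|\epsilon|)^3\big).
\]
If $Q>0$, the quadratic part is uniformly positive definite in $(z,\epsilon)$. This gives (1), and (2) is clear. For (3), note that $Q(\sigma)$ is the least value of $\lim\epsilon^{-2}\sec_{g_\epsilon}(\sigma_\epsilon)$ over smooth curves with $\sigma_0=\sigma$.
\end{proof}

Now let $\sigma$ be tangent to a flat $\Sigma$ with parallel frame $E_1,E_2$, and put $a=|E_1\wedge E_2|^2$. The second fundamental form of $\Sigma$ for $g_\epsilon$ is $\epsilon S+O(\epsilon^2)$, where for normal vectors $N$
\begin{equation}\label{eq:S}
2g(S(E_i,E_j),N)=(\nabla_{E_i}h)(E_j,N)+(\nabla_{E_j}h)(E_i,N)-(\nabla_Nh)(E_i,E_j).
\end{equation}
In particular, for a function $\varphi$ and a symmetric tensor $B$,
\begin{equation}\label{eq:Sphi}
h=-2\varphi B,\quad \varphi|_\Sigma=0\qquad\Longrightarrow\qquad S=B|_\Sigma\otimes\operatorname{grad}\varphi .
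\end{equation}
Here and below, restriction of a tensor to $\Sigma$ means pullback. By the Gauss equation, $Lh(\sigma)$ is the first variation of the intrinsic curvature of $\Sigma$ (compare \cite{Str}). Hence it depends only on $h|_\Sigma$. For a function $\psi$ and a parallel one-form $\alpha$ on $\Sigma$,
\begin{equation}\label{eq:L}
h|_\Sigma=\psi\,\alpha^2\qquad\Longrightarrow\qquad Lh=-\frac1{2a}\big(\alpha(E_1)E_2-\alpha(E_2)E_1\big)^2\psi .
\end{equation}

\begin{lem}\label{lem:GC}
Suppose that each $g_\epsilon$ induces a flat metric on $\Sigma$. Put $S_{ij}=S(E_i,E_j)$ and $D_i=\nabla_{E_1}S_{2i}-\nabla_{E_2}S_{1i}$. For normal vectors $N_1,N_2$, the coefficient of $\epsilon^2$ in $R_{g_\epsilon}(E_1+\epsilon N_1,E_2+\epsilon N_2)$ is
\begin{equation}\label{eq:GC}
|S_{12}|^2-g(S_{11},S_{22})+2g(D_2,N_1)-2g(D_1,N_2)+H(N_1,N_2),
\end{equation}
where $H(N_1,N_2)$ is the coefficient of $\epsilon^2$ in $R_g(E_1+\epsilon N_1,E_2+\epsilon N_2)$.
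\end{lem}

\begin{proof}
Expand in $N_1,N_2$. The constant term is given by the Gauss equation, the linear terms by the Codazzi equation, and the quadratic terms are $H$.
\end{proof}

Call $z\in T_\sigma\Gr_2(TM)$ \emph{vertical} if it does not move the base point. Whenever the minimum in \eqref{eq:Q} is attained at a vertical vector, $aQ(\sigma)$ is the minimum of \eqref{eq:GC}.

\subsection{Octonions}\label{sec:oct}
Let $(V,G)$ be $(\im\Oc,\mathsf G_2)$ for $n=6$ and $(\Oc,\Spin(7))$ for $n=7$. We identify $\mathfrak{so}(V)$ with $\Lambda^2V$ by $(p\wedge q)z=\la p,z\ra q-\la q,z\ra p$. The inner product is such that $|p\wedge q|=1$ for orthonormal $p,q$. Let $\Phi$ be the coassociative, respectively Cayley, $4$-form. A $4$-plane is \emph{calibrated} if $\Phi$ restricts to a unit volume form on it. We use the following standard facts \cite{HL,Bry}.

\begin{enumerate}
\item[(O1)] $G$ preserves $\Phi$. It acts transitively on orthonormal pairs and on calibrated $4$-planes. The complement $\HH^\perp$ of $\HH$ in $\Oc$ is calibrated.
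\item[(O2)] Let $X=x\wedge v$ with $x,v$ orthonormal, and let $C$ be their span. Define $J_X$ by $\la J_Xy,w\ra=\Phi(x,v,y,w)$. Then $\ker J_X$ contains $C$ and has dimension $9-n$, and $J_X$ is an orthogonal complex structure on $(\ker J_X)^\perp$.
\item[(O3)] For the appropriate sign of $\Phi$, the orthogonal projection of $X$ to the Lie algebra $\g$ of $G$ is $X_\g=(mX-J_X)/(m+1)$, where $m=n-4$.
\item[(O4)] The stabilizer of $\HH$ in $\mathsf G_2\subset G$ is $\SO(4)$. One of its two normal $3$-dimensional subgroups is our $\SU(2)$. The other induces $\SO(3)$ on $\im\HH$.
\end{enumerate}

\section{The starting metrics}\label{sec:start}

Let $M=\Sph(V)\times\Sph(V)$ with the product metric $g_0$, and write its points as $(x,y)$. For the diagonal action of $\SO(V)$ we have
\[
A^*=(Ax,Ay),\qquad \mu(p,q)=x\wedge p+y\wedge q.
\]
Let $g_1$ be the Cheeger deformation of $g_0$ along $\SO(V)$ with $t=2$. Until Section \ref{sec:drift}, $P$ and $\mu$ refer to this deformation. The metric $g_1$ is invariant under $\Or(V)$ and under the exchange of the factors. It makes sense for any Euclidean space $V$, and we will also need it for $\dim V=4$. Let $g_2=g_2(s)$ be the Cheeger deformation of $g_1$ along $G$ with parameter $s$, so that $g_2(0)=g_1$.

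For $2$-planes $C,C'\subset V$ consider the torus $T(C,C')=\Sph(C)\times\Sph(C')$ with angle coordinates $\theta_1,\theta_2$. Along it we write
\[
\partial_1=(v,0),\qquad\partial_2=(0,w),\qquad X=x\wedge v,\qquad Y=y\wedge w.
\]
The elements $X=\mu(\partial_1)$ and $Y=\mu(\partial_2)$ are constant.

\begin{dfn}
The torus $T(C,C')$ is of \emph{type I} if $C=C'$. In this case we measure both angles in the same way, so that $X=Y$. It is of \emph{type II} if $C\perp C'$, and \emph{calibrated} if in addition $C\oplus C'$ is calibrated. The sets of tangent planes to these tori are denoted by $\ZI$, $\ZII$ and $Z_\Phi$.
\end{dfn}

By (O2), $T(C,C')$ is calibrated exactly if $C'$ is a complex line for $J_X$. The tangent planes of all tori $T(C,C')$ form the manifold $\mathcal M$ of mixed planes, which is a torus bundle over $\Gr_2(V)\times\Gr_2(V)$. Hence $\ZI$, $\ZII$ and $Z_\Phi$ are compact submanifolds of $\Gr_2(TM)$, and $\ZI$ is disjoint from the other two.

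\begin{lem}\label{lem:start}\mbox{}
\begin{enumerate}
\item In angle coordinates, the tori of types I and II are flats of $g_1$. The metric $g_1$ is positive modulo $\ZI\cup\ZII$.
\item In angle coordinates, the tori of type I and the calibrated tori are flats of $g_2$. For $s>0$ the metric $g_2$ is positive modulo $\ZI\cup Z_\Phi$.
\end{enumerate}
\end{lem}

\begin{proof}
The $2$-planes invariant under $X$ are $C$ and the planes in $C^\perp$. Since $m>1$, (O2) and (O3) show that the $2$-planes invariant under $X_\g$ are $C$ and the complex lines of $J_X$. A skew map commutes with $Y$ exactly if it preserves $C'$. Also $[X_\g,Y_\g]=[X_\g,Y]_\g$.

So for the tori in (1), $X$ and $Y$ commute and act on the torus by translations. For the tori in (2) the same holds for $X_\g$ and $Y_\g$. The flats produced by Lemma \ref{lem:cheeger}(3) are therefore linear reparametrizations of the same tori. In particular, the maps $P$ of both deformations preserve the tangent planes in question.

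For the lower bounds, let $c$ denote various positive constants. The formula
\[
R_{g_0}((p,q),(p',q'))=|p\wedge p'|^2+|q\wedge q'|^2
\]
shows that $\sec_{g_0}\ge c\dist(\cdot,\mathcal M)^2$. For fixed skew $A$, the map $Y\mapsto[A,Y]$ is a Killing field on the oriented Grassmannian. On a closed manifold, the length of a Killing field is at least a constant times the distance to its zeros. Take $A=X$ and $A=X_\g$. By transitivity on $2$-planes the constants do not depend on $X$, so on $\mathcal M$ we get
\[
|[X,Y]|\ge c\dist(\cdot,\ZI\cup\ZII),\qquad |[X_\g,Y]|\ge c\dist(\cdot,\ZI\cup Z_\Phi).
\]
The equivariant map $Y\mapsto Y_\g$ is injective, because $C'$ is the plane that $Y_\g$ rotates fastest. As $G$ is transitive on oriented planes, this map is an embedding. Thus $|[X_\g,Y_\g]|\ge c\,|[X_\g,Y]|$.

Evaluated on orthonormal bases, $|[\mu(\xi),\mu(\eta)]|$ and $|[\mu(\xi)_\g,\mu(\eta)_\g]|$ are Lipschitz functions on $\Gr_2(TM)$. Comparing a plane with a nearest mixed plane, we see that $\sec_{g_0}$ plus the square of the first function is at least $c\dist(\cdot,\ZI\cup\ZII)^2$. The same holds for the second function and $\ZI\cup Z_\Phi$. Now apply Lemma \ref{lem:cheeger}(1), once for $g_1$ and twice for $g_2$.
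\end{proof}

\section{Tori of type II}\label{sec:II}

Define a $G$-invariant symmetric tensor on $M$ by $h_\Phi=-2\la x,y\ra B_\Phi$, where
\[
B_\Phi((p,q),(p',q'))=\tfrac19\big(\Phi(x,p,y,q')+\Phi(x,p',y,q)\big).
\]
It vanishes on the tori of type II, so $Lh_\Phi=0$ on those that are flats.

\begin{lem}\label{lem:dim4}
Let $\dim V=4$ and let $\Phi$ be a unit volume form. Then the family $g_1+\epsilon h_\Phi$ has $Q>0$ on $\ZII$.
\end{lem}

\begin{proof}
Let $\sigma\in\ZII$, so that $x,v,y,w$ is an orthonormal basis. The reflections of $V$ in $v^\perp$ and in $w^\perp$ fix $\sigma$, preserve $g_1$ and change the sign of $h_\Phi$. Their joint eigenspaces in $T_\sigma\Gr_2(TM)$ are orthogonal for $\operatorname{Hess}u_0$. The form $du_1$ vanishes on all of them except the one on which both reflections act by $-1$. This eigenspace is vertical, since no nonzero vector of $T_{(x,y)}M$ is reversed by both. So it suffices to bound \eqref{eq:GC} from below.

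Take $E_i=P\partial_i=3\partial_i$. Along the torus the $g_0$-gradient of $\la x,y\ra$ is $N=(y,x)$. Since $\mu(N)=0$, we have $PN=N$. Thus $N$ is also the $g_1$-gradient, and $|N|^2=2$. By \eqref{eq:Sphi},
\[
S_{11}=S_{22}=0,\qquad S_{12}=\pm N.
\]
Lemma \ref{lem:cheeger}(2) gives $\nabla_{E_1}N=(0,v)$ and $\nabla_{E_2}N=(w,0)$. Hence $D_1=\pm(0,v)$ and $D_2=\mp(w,0)$.

Write $N_i=P(p_i,q_i)$ and put $u=\la p_1,w\ra+\la q_2,v\ra$. The linear terms in \eqref{eq:GC} add up to $\mp2u$. The first order term of the bracket in Lemma \ref{lem:cheeger}(1) is
\[
[x\wedge p_1+y\wedge q_1,\,Y]+[X,\,x\wedge p_2+y\wedge q_2].
\]
Its component along $x\wedge y$ is $u$. Since $t^3/4=2$, this gives $H\ge2u^2$. So \eqref{eq:GC} is at least $2-2|u|+2u^2\ge\frac32$.
\end{proof}

\begin{theorem}\label{thm:g3}
Let $n\in\{6,7\}$. Arbitrarily $C^\infty$-close to $g_1$ there is a $G$-invariant metric $g_3$ that is positive modulo $\ZI$ and for which the tori of type I, in angle coordinates, are flats.
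\end{theorem}

\begin{proof}
We take $g_3=g_2(s)+\delta h_\Phi$, choosing first $s>0$ and then $\delta>0$ small.

\emph{Near $Z_\Phi$.} We claim that the family $g_2(s)+\epsilon h_\Phi$ has $Q>0$ on $Z_\Phi$ for small $s>0$. By (O1) it is enough to consider planes $\sigma$ tangent to $M'=\Sph(\HH^\perp)\times\Sph(\HH^\perp)$. Let $\iota\in\Or(V)$ be the identity on $\HH^\perp$ and minus the identity on its complement. Since $-\iota\in\SU(2)\subset G$, the map $\iota$ preserves every metric of the family, and its fixed point set is $M'$. So the minimum in \eqref{eq:Q} is attained on the fixed subspace of $\iota$, which is $T_\sigma\Gr_2(TM')$. As $M'$ is totally geodesic for the whole family, $Q(\sigma)$ can be computed in $M'$.

All tori of type II in $M'$ are calibrated, so they are flats for every $s\ge0$. For $s=0$ the induced family on $M'$ is the one in Lemma \ref{lem:dim4}. By Lemma \ref{lem:start}(1) their tangent planes form a nondegenerate zero set in $\Gr_2(TM')$ also at $s=0$. The claim follows by continuity in $s$. Fix such an $s>0$. By Lemma \ref{lem:Q}(1), $\sec_{g_3}>0$ on a fixed neighborhood of $Z_\Phi$ for all small $\delta>0$.

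\emph{Near $\ZI$.} The form $\Phi$ vanishes as soon as three of its arguments lie in $C$. So along $T(C,C)$ we have $h_\Phi(\partial_i,\cdot)=0$. For the same reason $h_\Phi(\partial_i,\partial_j)$ vanishes to second order along the torus, for any extension of the fields $\partial_i$. It follows that adding $\delta h_\Phi$ changes neither the induced metric nor $\nabla_{\partial_i}\partial_j=0$. Thus the tori remain flats.

The function $\sec_{g_3}$ therefore vanishes on $\ZI$, and by the Codazzi equation so does its vertical derivative. Over $\{x\ne\pm y\}$ the projection $\ZI\to M$ is a diffeomorphism, so there
\begin{equation}\label{eq:split}
T_\sigma\Gr_2(TM)=T_\sigma\ZI\oplus\{\text{vertical vectors}\}.
\end{equation}
Hence $d\sec_{g_3}=0$ on a dense subset of $\ZI$, and so on all of $\ZI$. The transversal Hessian is positive definite for $\delta=0$. By Taylor's formula, $\sec_{g_3}\ge c\dist(\cdot,\ZI)^2$ on a fixed neighborhood of $\ZI$ for all small $\delta$.

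Outside the two neighborhoods $\sec_{g_2}$ has a positive lower bound, so $\sec_{g_3}>0$ there for small $\delta$.
\end{proof}

\section{Tori of type I}\label{sec:I}

Fix an orthonormal basis $e,e',e''$ of $\im\HH$, and let $C_0$ be the span of $e$ and $e'$. For a $2$-plane $C$, let $\nu$ and $\nu'$ be the components of $e$ and $e'$ orthogonal to $C$. The function
\[
\rho=|\nu|^2+|\nu'|^2
\]
on $\ZI$ vanishes only on the tangent planes of $T(C_0,C_0)$.

The $\Or(V)$-invariant tensors $|dx|^2$, $\la x\wedge dx,y\wedge dy\ra$ and $|dy|^2$ restrict to $d\theta_1^2$, $d\theta_1d\theta_2$ and $d\theta_2^2$ on every torus of type I. We use them to extend any constant quadratic form $B$ in $d\theta_1,d\theta_2$ to an invariant tensor $\hat B$ on $M$. We will also use
\[
\kappa_{e,e'}=\big(\la e,e'\ra-\la e,x\ra\la e',x\ra\big)|dx|^2-\la e,dx\ra\la e',dx\ra,
\]
which restricts to $\la\nu,\nu'\ra\,d\theta_1^2$. The tensor $\kappa_{e,e}$ is defined in the same way and restricts to $|\nu|^2d\theta_1^2$.

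\subsection{Height functions}

\begin{lem}\label{lem:height}
There are $\SU(2)$-invariant symmetric tensors $h,h_2$ such that $h$ restricts to zero on all tori of type I and the family $g_1+\epsilon h+\epsilon^2h_2$ has $Q\ge4\rho$ on $\ZI$.
\end{lem}

\begin{proof}
On a torus of type I we use the frame
\[
E_1=P\partial_1=3\partial_1+2\partial_2,\qquad E_2=P\partial_2=2\partial_1+3\partial_2,
\]
for which $a=5$. Put $\beta=\frac15(7d\theta_1-3d\theta_2)$ and $\beta'=\frac15(7d\theta_2-3d\theta_1)$. In this frame the forms $B=2\,d\theta_1\beta$ and $B'=2\,d\theta_2\beta'$ have the matrices
\[
B=\begin{pmatrix}18&9\\9&4\end{pmatrix},\qquad B'=\begin{pmatrix}4&9\\9&18\end{pmatrix}.
\]

\emph{Step 1: A family that keeps the tori intrinsically flat.}
Let $U,U'$ be the constant vector fields on the torus that are $g_1$-dual to $2\beta,2\beta'$, and put
\[
W_0=\la e,v\ra U+\la e',w\ra U'.
\]
We have $d\la e,v\ra=-\la e,x\ra d\theta_1$ and $d\la e',w\ra=-\la e',y\ra d\theta_2$. So the pullback of the metric of the torus under $\theta\mapsto\theta+\epsilon W_0$ is the restriction of
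\[
\tilde g_\epsilon=g_1-2\epsilon\big(\la e,x\ra\hat B+\la e',y\ra\hat B'\big)+\epsilon^2\tilde h_2 .
\]
Here $\tilde h_2$ is a fixed linear combination of
\[
\la e,x\ra^2|dx|^2,\qquad \la e,x\ra\la e',y\ra\la x\wedge dx,y\wedge dy\ra,\qquad\la e',y\ra^2|dy|^2 .
\]
Thus $\tilde g_\epsilon$ is $\SU(2)$-invariant and induces a flat metric on every torus of type I. Let $\tilde Q$ be its function \eqref{eq:Q}. By \eqref{eq:split}, $5\tilde Q$ is the minimum of \eqref{eq:GC} wherever $x\ne\pm y$.

\emph{Step 2: The estimate.}
The tensor $S$ is linear in $(e,e')$. The components of $e,e'$ in $C$ do not contribute to it, since they give a perturbation invariant under the reflection of $V$ in $C$, whose fixed point set is the torus. So \eqref{eq:Sphi} gives
\[
S=B\otimes N+B'\otimes N',\qquad N=P(\nu,0),\quad N'=P(0,\nu').
\]
Since $P(\nu,0)=(3\nu,2\la x,y\ra\nu)$, we have
\[
|N|^2=3|\nu|^2,\qquad|N'|^2=3|\nu'|^2,\qquad g_1(N,N')=2\la x,y\ra\la\nu,\nu'\ra.
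\]
With $9^2-18\cdot4=9$ and $18^2+4^2-2\cdot9^2=178$ this yields
\begin{equation}\label{eq:gain}
|S_{12}|^2-g_1(S_{11},S_{22})=27\rho-356\la x,y\ra\la\nu,\nu'\ra .
\end{equation}

The field $N$ is invariant under the rotations of $C$, so Lemma \ref{lem:cheeger}(2) computes its derivatives. The field $\eta=(\nu,0)$ is $g_0$-parallel and $\mu(\eta)=x\wedge\nu$. The derivative of $\mu(\eta)$ is $v\wedge\nu$ along $\partial_1$ and zero along $\partial_2$. Also $[X,x\wedge\nu]=v\wedge\nu$ and $(v\wedge\nu)^*=\la v,y\ra(0,\nu)$. Using the symmetry between the factors for $N'$, we find
\begin{align*}
\nabla_{E_1}N&=4\la v,y\ra(0,\nu),&\nabla_{E_2}N&=2\la v,y\ra(0,\nu),\\
\nabla_{E_1}N'&=2\la w,x\ra(\nu',0),&\nabla_{E_2}N'&=4\la w,x\ra(\nu',0).
\end{align*}
Inserting the matrices $B$ and $B'$ gives
\[
D_1=2\la w,x\ra(\nu',0),\qquad D_2=-2\la v,y\ra(0,\nu).
\]
Write $N_i=P(p_i,q_i)$ with $p_i,q_i\in C^\perp$. The term $R_{g_0}$ in Lemma \ref{lem:cheeger}(1) shows that $H\ge|q_1|^2+|p_2|^2$. So the last three terms of \eqref{eq:GC} add up to at least
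\[
-4|\nu||q_1|-4|\nu'||p_2|+|q_1|^2+|p_2|^2\ge-4\rho .
\]
Together with \eqref{eq:gain} this proves
\[
5\tilde Q\ge23\rho-356\la x,y\ra\la\nu,\nu'\ra
\]
for $x\ne\pm y$, and by continuity on all of $\ZI$.

\emph{Step 3: The mixed term.}
On the torus $\la x,y\ra=\cos(\theta_1-\theta_2)$, and $3E_2-2E_1=5\partial_2$. By \eqref{eq:L},
\[
5L\big(\la x,y\ra\kappa_{e,e'}\big)=\tfrac{25}2\la x,y\ra\la\nu,\nu'\ra.
\]
Add $\frac{712}{25}\epsilon^2\la x,y\ra\kappa_{e,e'}$ to $\tilde g_\epsilon$. By Lemma \ref{lem:Q}(2) the new family has $Q\ge\frac{23}5\rho\ge4\rho$.

\emph{Step 4: A change of gauge.}
The one-forms $\la e,(x\wedge dx)x\ra$ and $\la e,(y\wedge dy)x\ra$ on $M$ restrict to $\la e,v\ra d\theta_1$ and $\la e,v\ra d\theta_2$. There are similar forms for $\la e',w\ra d\theta_i$. So a single $\SU(2)$-invariant one-form restricts to $2\la e,v\ra\beta+2\la e',w\ra\beta'$ on all tori of type I. Its $g_1$-dual vector field $W$ has tangential part $W_0$. The tori are totally geodesic, so the Lie derivative $\mathcal L_Wg_1$ has the same restriction to them as the first order term of $\tilde g_\epsilon$.

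Pull the family back by the time $\epsilon$ flow of $-W$, and let $h,h_2$ be the first two Taylor coefficients of the result. Then $h$ restricts to zero on the tori, and $Q$ is unchanged by Lemma \ref{lem:Q}(3).
\end{proof}

\subsection{Drifting flats}\label{sec:drift}

On a closed flat torus, $Lh'$ has mean zero for every $h'$ by Gauss--Bonnet. So no second order correction can make $Q$ positive on $T(C_0,C_0)$. We first deform the metric so that this torus is no longer a flat.

By (O4) there is $K\in\g$ that generates a circle commuting with $\SU(2)$ and acts on $\im\HH$ as $e\wedge e'+e\wedge e''$. For a $2$-plane $C$ put
\[
\ell_C(r)=\dist\big(e,\exp(rK)C\big)^2 .
\]
For $g=g_1$, or $g=g_3$ as in Theorem \ref{thm:g3}, define a function on $\ZI$ by
\[
\Delta_g=\frac{g(K^*,\partial_2)^2}{2\,|\partial_1\wedge\partial_2|_g^2}\;\ell_C''(0).
\]

\begin{lem}\label{lem:Delta}
There are $c>0$ and a metric $g_3$ as in Theorem \ref{thm:g3} such that
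\[
Q_3+c\,\Delta_{g_3}>0\quad\text{on }\ZI,
\]
where $Q_3$ is the function \eqref{eq:Q} of the family $g_3+\epsilon h+\epsilon^2h_2$.
\end{lem}

\begin{proof}
The component of $Ke$ orthogonal to $C_0$ is $e''$, so $\ell_{C_0}''(0)=2$. The tangential part of $K^*$ along $T(C_0,C_0)$ is $\partial_1+\partial_2=\frac15(E_1+E_2)$. Hence $g_1(K^*,\partial_2)=\frac15$ there, and $\Delta_{g_1}>0$ near $\{\rho=0\}$. By compactness, $4\rho+c\Delta_{g_1}>0$ on $\ZI$ for some $c>0$. Lemma \ref{lem:height} now gives the inequality with $g_1$ in place of $g_3$.

The tori of type I are flats of $g_3$ on which $h$ vanishes, so $Q_3$ is defined. The set $\ZI$ is already nondegenerate for $g_1$. So the strict inequality persists for $g_3$ close to $g_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:A}]
Fix $c$ and $g_3$ as in Lemma \ref{lem:Delta}. Let $g_3^\tau$ be the Cheeger deformation of $g_3$ along the circle generated by $K$, with parameter $\tau$ and with $K$ of unit length. Then
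\[
P_\tau\xi=\xi+\tau g_3(K^*,\xi)K^* .
\]
For a symmetric tensor $b$ define $b^\tau$ by $b^\tau(P_\tau\xi,P_\tau\eta)=b(\xi,\eta)$. Put $Z_\tau=P_\tau\ZI$.

Let $\sigma\in\ZI$ be tangent to $T(C,C)$. Parametrize this torus by $f(\theta)$, shifting the angles so that $f(0)$ is the base point of $\sigma$. By Lemma \ref{lem:cheeger}(3), the numbers $\lambda_i=g_3(K^*,\partial_i)$ are constant and
\[
F(\theta)=\gamma(\theta)f(\theta),\qquad\gamma(\theta)=\exp\big(\tau(\lambda_1\theta_1+\lambda_2\theta_2)K\big),
\]
is a flat of $g_3^\tau$ tangent to $P_\tau\sigma$. Together with Lemma \ref{lem:cheeger}(1), this shows that $g_3^\tau$ is positive modulo $Z_\tau$.

The coordinate fields of $F$ are $P_\tau\gamma_*\partial_i$. The vectors $\gamma_*\partial_i$ are the angle fields of the type I torus $T(\gamma C,\gamma C)$. Therefore
\[
F^*h^\tau=0,\qquad F^*\kappa_{e,e}^\tau=\ell_C\big(\tau(\lambda_1\theta_1+\lambda_2\theta_2)\big)\,d\theta_1^2 .
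\]
Let $L_\tau$ be the first variation of curvature at $g_3^\tau$. The first equation gives $L_\tau h^\tau=0$ on $Z_\tau$. The second, with \eqref{eq:L}, gives
\[
-\tau^{-2}\,L_\tau\kappa_{e,e}^\tau(P_\tau\sigma)=\frac{\lambda_2^2}{2\det F^*g_3^\tau}\;\ell_C''(0).
\]
As $\tau\to0$ the right hand side converges to $\Delta_{g_3}(\sigma)$, uniformly in $\sigma$.

Let $Q_\tau$ be the function \eqref{eq:Q} of the family $g_3^\tau+\epsilon h^\tau+\epsilon^2h_2^\tau$ on $Z_\tau$. These data depend smoothly on $\tau\ge0$, so $Q_\tau\circ P_\tau\to Q_3$ uniformly. By Lemma \ref{lem:Delta} we can fix $\tau>0$ such that
\[
Q_\tau-c\,\tau^{-2}L_\tau\kappa_{e,e}^\tau>0\quad\text{on }Z_\tau .
\]
By Lemma \ref{lem:Q}(2), the left hand side is the function $Q$ of
\[
g_\epsilon=g_3^\tau+\epsilon h^\tau+\epsilon^2\big(h_2^\tau-c\,\tau^{-2}\kappa_{e,e}^\tau\big).
\]
By Lemma \ref{lem:Q}(1), $\sec_{g_\epsilon}>0$ on a fixed neighborhood of $Z_\tau$ for small $\epsilon>0$. Outside this neighborhood $\sec_{g_3^\tau}$ has a positive lower bound. So $g_\epsilon$ has positive sectional curvature for small $\epsilon>0$.

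Finally, $g_3$, $h$, $h_2$, $\kappa_{e,e}$ and $K^*$ are $\SU(2)$-invariant. Hence so are $P_\tau$ and $g_\epsilon$.
\end{proof}

Corollary \ref{main:B} follows by taking $n=7$ and any circle in $\SU(2)$.

\section{Low dimensions}\label{sec:low}

Cohomology has rational coefficients in this section. Let $M$ be a closed oriented positively curved manifold of even dimension $d$, with an effective isometric action of a torus $T$. The components of $M^T$ are totally geodesic, orientable and of even dimension, and $\chi(M)=\chi(M^T)$. We use the following results.
\begin{enumerate}
\item $M^T$ is nonempty (Berger; see \cite{GS94}).
\item Two closed totally geodesic submanifolds intersect if their dimensions add up to at least $d$ \cite{Fra}.
\item If $T$ is a circle and $F\subset M^T$ is a component of codimension $k$, then the inclusion $F\to M$ is $(d-2k+2)$-connected \cite[Theorem 2.1]{Wil}.
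\item If $T=T^2$ and the isotropy weights at a component $F\subset M^T$ lie on two lines, then $H^{\mathrm{odd}}(F)=0$ \cite[Theorem E]{NWb}.
\end{enumerate}
By Myers' theorem and Poincar\'e duality, the odd cohomology of a component $F$ lies in degrees $3,\dots,\dim F-3$. In particular it vanishes if $\dim F\le4$.

\begin{lem}\label{lem:codim4}
If $T$ is a circle and $F\subset M^T$ is a component of codimension $k\le4$, then $H^{\mathrm{odd}}(F)=0$.
\end{lem}

\begin{proof}
Suppose not. Then there are classes $\alpha,\alpha'\in H^*(F)$, of odd degrees at most $\dim F-3$, whose product is the orientation class. By (3) the inclusion $F\to M$ is $(\dim F-2)$-connected, and so is the induced map of Borel constructions. Hence $\alpha\otimes1$ and $\alpha'\otimes1$ in $H_T^*(F)=H^*(F)\otimes H^*(BT)$ are restrictions of classes $\bar\alpha,\bar\alpha'\in H_T^*(M)$.

The product $\bar\alpha\bar\alpha'$ has degree less than $d$, so its equivariant integral over $M$ is zero. By the localization formula \cite{AB}, this integral equals
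\[
\sum_{F'}\int_{F'}\frac{\bar\alpha\bar\alpha'|_{F'}}{e_T(F')},
\]
where $F'$ runs over the components of $M^T$ and $e_T(F')$ is the equivariant Euler class of the normal bundle. The term of $F$ is nonzero. By (2) every other component has dimension at most $2$. Such a component has no odd equivariant cohomology, so $\bar\alpha$ restricts to zero on it. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:C}]
After passing to the orientation cover and lifting the action, we may assume that $M$ is oriented. By (1) it suffices to show that no component $F$ of $M^T$ has odd cohomology. We may assume $\dim F\ge6$. If $r=1$, then $F$ has codimension at most $4$, and Lemma \ref{lem:codim4} applies.

If $r=2$, then $F$ has codimension at most $16$. The weights at $F$ span the dual of the Lie algebra of $T$, so by (4) we may assume that they occupy at least three lines. The weight spaces belonging to one of these lines then have total real dimension at most $4$. Let $\Sph^1\subset T$ be the circle annihilated by this line, and let $M'$ be its fixed point component containing $F$. The circle $T/\Sph^1$ acts almost effectively on $M'$, and $F$ is a fixed point component of codimension at most $4$. Now apply Lemma \ref{lem:codim4} to $M'$.
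\end{proof}

\end{document}
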